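\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tauc}{\tau_{\mathrm{cov}}}
\newcommand{\reff}{R_{\mathrm{eff}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf Fluctuations of cover times and Gaussian free fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants and on every finite graph, the scale on which the maximum of the Gaussian free field is exponentially concentrated. Its square is the largest ratio, over vertex sets $A$, of the resistance of $A$ to $\log(2/\mu(A))$, where $\mu$ is the law of the location of the maximum. On vertex-transitive graphs this gives the order of the variance as an explicit function of the spectrum. Tightness of the maximum on the two-dimensional torus is a special case, and is obtained without estimating the expected maximum.

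We deduce a formula for the fluctuations of the cover time of an arbitrary graph, accurate up to universal factors and an additive $O(\thit\log\log n)$, where $\thit$ is the maximal hitting time. Ding, Lee, and Peres asked whether the cover time is always concentrated on the scale $\thit$. It is not, and the formula identifies the correct scale up to that additive error.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Run the simple random walk on a finite, connected graph $G=(V,E)$ with $n\ge2$ vertices and stationary measure $\pi$. Let $T_A$ be the hitting time of $A\subseteq V$, let $\tauc=\max_vT_v$, and put
\[
\tcov=\max_v\E_v\tauc,\qquad \thit=\max_{u,v}\E_uT_v,\qquad \ell=\log\frac{2\tcov}{\thit}.
\]
Matthews' bound \cite{Mat} gives $\log2\le\ell\le\log\log n+O(1)$.

Let $\{\eta_v\}_{v\in V}$ be the Gaussian free field (GFF) on $G$, normalized by $\sum_v\pi_v\eta_v=0$, and let $M=\max_v\eta_v$. Ding, Lee, and Peres \cite{DLP} proved that $\tcov\asymp|E|(\E M)^2$, where $\asymp$ means that the ratio of the two sides lies between universal positive constants. Talagrand's majorizing measures theorem \cite{Tal87} then expresses the mean cover time through the geometry of $G$. Our aim is to do the same for the fluctuations.

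We measure the fluctuations of a random variable $X$ by the scale of its exponential concentration,
\[
\fl(X)=\|X-\E X\|_{\psi_1},\qquad \|Y\|_{\psi_1}=\inf\{a>0:\E e^{|Y|/a}\le2\}.
\]
Let $\mu$ be the law of the vertex at which $\eta$ is maximal, and define
\begin{equation}\label{eq:tstar}
t_*=\max_{\emptyset\ne A\subseteq V}\ \frac{\E_\pi T_A}{\log(2/\mu(A))}.
\end{equation}
Thus $t_*$ is large when some set is hard to hit and is nevertheless fairly likely to contain the maximum.

\begin{theorem}\label{thm:cover}
For every finite, connected graph and every starting vertex,
\[
\fl(\tauc)+\ell\,\thit\ \asymp\ \sqrt{\tcov\,t_*}+\ell\,\thit .
\]
\end{theorem}

This rests on two results, one about the free field alone and one connecting it to the walk.

\medskip\noindent{\bf The maximum of the free field.}
The majorizing measures theorem describes $\E M$ but not the size of $M-\E M$. Gaussian concentration bounds the latter by the largest standard deviation of a coordinate, and this is often far from the truth. Our main result gives the correct order for every free field, with no error term.

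\begin{theorem}[Fluctuations of the maximum]\label{thm:gffsimple}
For every finite, connected graph, $\fl(M)^2\asymp t_*/|E|$. If the field is instead normalized by $\eta_{v_0}=0$, then
\[
\fl\Big(\max_v\eta_v\Big)^2\ \asymp\ \max_{\emptyset\neq A\subseteq V}\ \frac{\reff(v_0,A)}{\log(2/\mu(A))},
\]
where $\reff$ is the effective resistance.
\end{theorem}

\medskip\noindent{\bf A coupling.}
The second result compares the laws of $\tauc$ and $M$.

\begin{theorem}\label{thm:coupling}
There is a universal constant $C$ such that, for every finite, connected graph and every starting vertex, $\tauc$ and $M$ can be coupled so that
\[
\P\Big(\big|\tauc-|E|M^2\big|>C\,\thit\,(\ell+r)\Big)\le e^{-r}\qquad\text{for all }r\ge0.
\]
\end{theorem}

The term $\ell$ is necessary here. On the complete graph, $\tauc=n\log n+O(n)$ and $|E|M^2=n\log n-\frac n2\log\log n+O(n)$ in probability. We do not know whether the factor $\ell$ is necessary in Theorem \ref{thm:cover}.

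\medskip\noindent{\bf Transitive graphs.}
If $G$ is vertex-transitive, then $\mu$ is uniform and the formulas become explicit. Let $0=\gamma_0<\gamma_1\le\dots\le\gamma_{n-1}$ be the eigenvalues of $I-P$, where $P$ is the transition matrix.

\begin{theorem}\label{thm:transitive}
For every finite, connected, vertex-transitive graph,
\[
|E|\var M\ \asymp\ t_*\ \asymp\ \max_{1\le k<n}\ \frac1{\log(k+1)}\sum_{i=1}^k\frac1{\gamma_i},
\]
and $\sqrt{\var\tauc}+\ell\,\thit\asymp\sqrt{\tcov\,t_*}+\ell\,\thit$.
\end{theorem}

On the torus $\mathbb Z_N^2$ one has $\gamma_i\asymp i/N^2$. Hence $\var M\asymp1$ and $M-\E M$ has exponential tails, uniformly in $N$. This is the torus version of the tightness theorem of Bramson and Zeitouni \cite{BZ}. Theorem \ref{thm:transitive} identifies all transitive graphs with this behavior. It also bears on the following question.

\begin{question}[{\cite[\S5]{DLP}}]\label{q:DLP}
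Is $\var\tauc=O(\thit^2)$ on every graph? Does $(\tauc-\tcov)/\thit$ have uniformly exponential tails?
\end{question}

Join two copies of the complete graph by a perfect matching. The result is transitive, with $\thit\asymp n$ and $\tcov\asymp n\log n$. Taking $A$ to be one of the copies shows that $t_*\asymp n$. So $\var\tauc\asymp\thit^2\log n$, and both answers are negative. By Theorem \ref{thm:cover}, exponential concentration on the scale $\ell\,\thit$ holds if and only if $\tcov\,t_*=O(\ell^2\thit^2)$.

\subsection{Related work}

Aldous \cite{Ald} proved that $\tauc/\tcov\to1$ in probability when $\thit=o(\tcov)$. Following \cite{DLP} and Ding \cite{Ding14}, Zhai \cite{Zhai} showed that $\tauc$ is exponentially concentrated around $|E|(\E M)^2$ on the scale $\sqrt{\tcov\thit}$. His proof uses a stochastic domination also found by Lupu \cite{Lupu}. To our knowledge this was the best general bound. Since $t_*\le\thit/\log2$, it corresponds to the worst case of Theorem \ref{thm:cover}. Ding and Zeitouni \cite{DZ} showed that the cover time and the free field differ at second order on the binary tree.

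Finer results are known for particular families. Belius \cite{Bel} obtained Gumbel fluctuations on tori of dimension at least three. Berestycki, Hermon, and Teyssier \cite{BHT} extended this to transitive graphs of bounded degree under a sharp diameter condition. Limit laws are known for binary trees \cite{CLS}, for wired planar domains \cite{LS}, and for the discrete and Brownian two-dimensional torus \cite{Zhou,DRoZ}. For these families they are more precise than Theorem \ref{thm:cover}.

For the planar GFF, Bolthausen, Deuschel, and Zeitouni \cite{BDZ} proved tightness of the maximum along a subsequence. Full tightness was obtained in \cite{BZ} by computing $\E M$ to within $O(1)$. See \cite{Ding13} for tail bounds and \cite{DRZ} for general log-correlated fields. For arbitrary Gaussian fields, Chatterjee \cite{Cha} related small variance to chaos and multiple peaks (see also \cite{DEZ}), and bounded it by Talagrand's hypercontractive method \cite{Tal94}. That method also uses the law of the maximizer, but it sums over scales, and it loses an unbounded factor already on the binary tree. Ratios such as \eqref{eq:tstar} are familiar from Maz'ya's capacity criteria for Sobolev inequalities \cite{Maz}.

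Two devices used below come from earlier work. Revealing a free field by increasing its mass is an instance of the Polchinski flow and of Eldan's stochastic localization \cite{BBD,Eld}. The integration by parts in Section \ref{sec:transport} is the one behind the isomorphism theorems of Brydges, Fr\"ohlich, and Spencer \cite{BFS} and Dynkin \cite{Dyn}; related martingales appear in \cite{ST}.

\subsection{Preliminaries}

We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. The letters $c,C$ denote universal positive constants, and $\ip\cdot\cdot$ is the standard inner product on $\R^V$.

\medskip\noindent{\bf Networks and free fields.}
A network is a finite set $V$ with symmetric conductances $c_{xy}\ge0$. Unless stated otherwise it is connected and has at least two vertices. Put $c_x=\sum_yc_{xy}$, $\C=\sum_xc_x$ and $\pi_x=c_x/\C$. The walk steps from $x$ to $y$ with probability $c_{xy}/c_x$. A graph has unit conductances, so that $\C=2|E|$. The Laplacian is $\Delta f(x)=\sum_yc_{xy}(f(x)-f(y))$.

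For a probability measure $\nu$ on $V$, the {\em $\nu$-centered GFF} has density proportional to $e^{-\ip\eta{\Delta\eta}/2}$ on the hyperplane $\ip\nu\eta=0$. Subtracting the constant $\ip{\nu'}\eta$ turns it into the $\nu'$-centered GFF. Its covariance $K$ satisfies
\begin{equation}\label{eq:K}
\Delta K(\cdot,v)=\delta_v-\nu,\qquad \ip\nu{K(\cdot,v)}=0.
\end{equation}
The {\em resistance} of a nonempty set $A$ is
\[
R(A)=\min\big\{\E\ip\alpha\eta^2:\ \alpha\text{ a probability measure on }A\big\}.
\]
Here $\E\ip\alpha\eta^2=\ip{\alpha-\nu}{\Delta^{+}(\alpha-\nu)}$, with $\Delta^+$ the pseudoinverse, is the least energy of a flow from $\alpha$ to $\nu$. By convexity, $\alpha$ is a minimizer exactly when $K\alpha\ge\ip\alpha{K\alpha}$ on $A$.

For $\nu=\delta_{v_0}$, Thomson's principle gives $R(A)=\reff(v_0,A)$. For $\nu=\pi$,
\begin{equation}\label{eq:RA}
R(A)=\E_\pi T_A/\C .
\end{equation}
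To see this, let $h(x)=\E_xT_A/\C$. Then $\Delta h=\pi$ off $A$ and $\Delta h\le0$ on $A$, so $\alpha=\pi-\Delta h$ is a probability measure on $A$. By \eqref{eq:K}, $K\alpha=\ip\pi h-h$, which equals $\ip\pi h$ on $A$.

\medskip\noindent{\bf Gaussian inequalities.}
Let $Z$ be a standard normal variable and $\bar\Phi(a)=\P(Z>a)$. We use the Cameron--Martin formula, the Gaussian Poincar\'e and concentration inequalities \cite{Led}, and the following facts.

\begin{itemize}
\item[(G1)] {\em Isoperimetry} \cite{Led}. Let $g$ be a Gaussian vector whose coordinates have variance at most $r$. If $\P(g\in B)=\bar\Phi(a)$ and $\delta>0$, then with probability at least
\[
\bar\Phi(a-\delta)\ \ge\ e^{a\delta-\delta^2/2}\,\bar\Phi(a),
\]
some point of $B$ is within $\ell^\infty$-distance $\delta\sqrt r$ of $g$.

\item[(G2)] {\em Ehrhard's inequality} \cite{Ehr}. The maximum $X$ of a nondegenerate Gaussian vector, with any mean, has the law of $\chi(Z)$ for a convex increasing function $\chi$.

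\item[(G3)] {\em The FKG inequality} \cite{KR}. Let $\zeta$ be a Gaussian vector whose inverse covariance has nonpositive off-diagonal entries. Conditionally on $\zeta\le\theta$ (coordinatewise), increasing functions of $\zeta$ are nonnegatively correlated. In particular, $\E[\zeta_z\mid\zeta\le\theta]$ is increasing in $\theta$.
\end{itemize}

Let $m=\chi(0)$ be the median in (G2). Convexity gives $\chi(0)-\chi(-z)\le\chi(z)-\chi(0)$, and hence (cf.\ \cite{PV})
\begin{equation}\label{eq:skew}
\P(X<m-x)\le\P(X>m+x)\ \ (x\ge0),\qquad m\le\E X,\qquad \var X\le18\,\E(X-\E X)_+^2 .
\end{equation}
For the last inequality, combine $\var X\le2\E(X-m)_+^2$ with $\E X-m\le2\E(X-\E X)_-=2\E(X-\E X)_+$.

\subsection{Outline}

By \eqref{eq:RA}, Theorem \ref{thm:gffsimple} is contained in the following statement, which also allows an arbitrary mean.

\begin{theorem}\label{thm:gff}
Let $\eta$ be the $\nu$-centered GFF on a network, let $b\in\R^V$, and let $M=\max_v(\eta_v+b_v)$. If $\mu$ is the law of the maximizing vertex, then
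\[
\fl(M)^2\ \asymp\ \Theta:=\max_{\emptyset\ne A\subseteq V}\frac{R(A)}{\log(2/\mu(A))}.
\]
\end{theorem}

The maximizer is almost surely unique, and $\mu$ charges every vertex. Theorems \ref{thm:cover}, \ref{thm:coupling} and \ref{thm:transitive} will also be proved for networks, with $\C/2$ in place of $|E|$.

\medskip\noindent{\bf Scales.}
The lower bound in Theorem \ref{thm:gff} follows by shifting the field upward on $A$. For the upper bound, we split the field into a fine part, which is the GFF with killing $\lambda\mu$, and an independent coarse part. In Section \ref{sec:res} we show that, when $\Theta\asymp1$, the coarse part has variance $O(\log(e\lambda))$ at every vertex. In this sense, seen from $\mu$, every network is at worst log-correlated.

\medskip\noindent{\bf A self-bounding inequality for the variance.}
As $\lambda$ increases, the conditional mean of $M$ is a martingale, and $\var M$ is an integral over $\lambda$ of squared influences. In Section \ref{sec:max} we show that only the influences coming from the event that $M$ exceeds its conditional mean by a large constant need to be controlled. By the FKG inequality, wherever such a restricted influence is large, the full influence is large on a whole neighborhood. By isoperimetry that neighborhood is much more likely. So the restricted influences are a small fraction of the full ones, up to an error that is integrable in $\lambda$. This gives an inequality of the form $\var M\le C+\frac12\var M$, in which the number of scales plays no role.

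\medskip\noindent{\bf Covering the level sets.}
In Section \ref{sec:cover} we take the walk and the field to be independent, and study the time $T(s)$ needed to cover $\{\eta>s\}$. An exact identity says that, in law, $T(s)$ decreases at a speed equal to the height of the last point covered. That height is $s+O(\thit/s)$ when $\C=1$, and integrating over $s$ gives Theorem \ref{thm:coupling}.

\section{Resistance and the location of the maximum}\label{sec:res}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
In the setting of Theorem \ref{thm:gff}, $\Theta\le36\fl(M)^2$.
\end{lemma}

\begin{proof}
Let $a=\fl(M)$. Fix $A$ with $R=R(A)>0$, and put $k=\log(2/\mu(A))\ge\log2$. Since $\P(M<\E M-2ka)\le2e^{-2k}\le\mu(A)/2$, the set
\[
B=\Big\{\eta:\max_{v\in A}(\eta_v+b_v)\ge\E M-2ka\Big\}
\]
has probability at least $\mu(A)/2=e^{-k}$.

Let $\alpha$ attain $R(A)$, and put $h=\sqrt{k/R}\,K\alpha$. Then $h\ge\sqrt{kR}$ on $A$, and the squared Cameron--Martin norm of $h$ is $k$. The Cameron--Martin formula and Cauchy--Schwarz give $\P(B+h)\ge e^{-k}\P(B)^2\ge e^{-3k}$. Therefore
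\[
e^{-3k}\le\P\big(M\ge\E M-2ka+\sqrt{kR}\big)\le2\exp\big(2k-\sqrt{kR}/a\big),
\]
and so $\sqrt{kR}\le6ka$.
\end{proof}

\subsection{Level sets of the Green function}

\begin{lemma}\label{lem:level}
Let $K$ and $R$ belong to the $\nu$-centered GFF. Let $\mu$ be a probability measure of full support such that $R(A)\le\theta\log(2/\mu(A))$ for all nonempty $A$. Then for all $v\in V$ and $u>0$,
\[
\mu\{x:K(x,v)\ge u\}\le2e^{-u/\theta}.
\]
\end{lemma}

\begin{proof}
Write $f=K(\cdot,v)$ and $A=\{f\ge u\}$. It suffices to show that $R(A)\ge u$ when $A\neq\emptyset$. Let $h=(u-f)_+$. By \eqref{eq:K}, $\ip\nu h\ge u$. Also $(h_x-h_y)^2\le-(h_x-h_y)(f_x-f_y)$ for all $x,y$, so
\[
\ip h{\Delta h}\le-\ip h{\Delta f}=\ip\nu h-h(v)\le\ip\nu h .
\]
If $\alpha$ is a probability measure on $A$, then $\ip\alpha h=0$, and Cauchy--Schwarz gives
\[
\ip\nu h^2=\ip{\nu-\alpha}h^2\le\E\ip\alpha\eta^2\cdot\ip h{\Delta h}.
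\]
Thus $\E\ip\alpha\eta^2\ge\ip\nu h\ge u$.
\end{proof}

\subsection{The coarse field}

Now take $\nu=\mu$. Let $e_0=\1,e_1,\dots,e_{n-1}$ be an orthonormal basis of $\ell^2(\mu)$ with $\Delta e_i=\gamma_i\diag(\mu)e_i$. The covariance of the $\mu$-centered GFF and the Green function with killing $\lambda\mu$ are
\[
K=\sum_{i\ge1}\frac{e_ie_i^{T}}{\gamma_i},\qquad
\Gamma_\lambda=(\Delta+\lambda\diag\mu)^{-1}=\sum_{i\ge0}\frac{e_ie_i^{T}}{\gamma_i+\lambda}.
\]
Apart from the constant mode, the diagonal of $K-\Gamma_\lambda$ is
\begin{equation}\label{eq:r}
r_v(\lambda)=\sum_{i\ge1}\frac{\lambda\,e_i(v)^2}{\gamma_i(\gamma_i+\lambda)}.
\end{equation}

\begin{lemma}\label{lem:coarse}
If the hypothesis of Lemma \ref{lem:level} holds with $\nu=\mu$, then $r_v(\lambda)\lesssim\theta\log(e\lambda\theta)$ for all $v$ and all $\lambda\ge1/\theta$.
\end{lemma}

\begin{proof}
Rescale the conductances so that $\theta=1$, and write $r=r_v(\lambda)$. The function $q=\lambda\Gamma_\lambda(\cdot,v)$ is a probability density with respect to $\mu$. The spectral formulas give
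\[
r=\int q\,K(\cdot,v)\,d\mu,\qquad \int q^2\,d\mu\le1+\lambda r .
\]
By Lemma \ref{lem:level}, $\int e^{K(\cdot,v)/2}d\mu\le3$. Jensen's inequality and Cauchy--Schwarz now yield
\[
e^{r/4}\le\int q\,e^{K(\cdot,v)/4}\,d\mu\le\sqrt{3(1+\lambda r)}\le\sqrt{3\lambda(1+r)},
\]
so $r\lesssim\log(e\lambda)$.
\end{proof}

\section{The maximum of the free field}\label{sec:max}

The next proposition is the heart of the paper. The network in it may be disconnected, and $\rho$ need not be a probability measure. This freedom will let us pass from variances to exponential tails.

\begin{prop}\label{prop:var}
Let $\Delta$ be the Laplacian of a possibly disconnected network, let $\rho\in(0,\infty)^V$, and put $\Gamma_\lambda=(\Delta+\lambda\diag\rho)^{-1}$. Let $\varphi$ be a Gaussian vector, with any mean, whose covariance dominates $\Gamma_1$ in the positive semidefinite order. Let $v^*$ be the vertex maximizing $\varphi$. Suppose that for some $\kappa\ge1$, all $v\in V$ and all $\lambda\ge1$,
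\begin{equation}\label{eq:hyp}
\P(v^*=v)\le\rho_v,\qquad \var\varphi_v-\Gamma_\lambda(v,v)\le\kappa\log(e\lambda).
\end{equation}
Then $\var(\max_v\varphi_v)\lesssim\kappa$.
\end{prop}

In the proof we write $M=\max_v\varphi_v$ and fix $w=96\sqrt\kappa$. We will use that $\Gamma_\lambda$ is symmetric with nonnegative entries, and that
\begin{equation}\label{eq:mass}
\Gamma_\lambda\rho=\lambda^{-1}\1,\qquad -\frac{d}{d\lambda}\Gamma_\lambda=\Gamma_\lambda\diag(\rho)\Gamma_\lambda .
\end{equation}

\subsection{Revealing the field}

Let $B$ be a standard Brownian motion in $\R^V$. Let $g_1$ be an independent Gaussian vector with the mean of $\varphi$ and covariance $\mathrm{Cov}(\varphi)-\Gamma_1$. Set
\[
g_\lambda=g_1+\int_1^\lambda\Gamma_s\diag(\rho)^{1/2}\,dB_s .
\]
By \eqref{eq:mass} we may take $\varphi=g_\infty$. Then $\zeta_\lambda=\varphi-g_\lambda$ is independent of $(g_s)_{s\le\lambda}$ and has covariance $\Gamma_\lambda$. By \eqref{eq:hyp}, $\var g_\lambda(v)\le\kappa\log(e\lambda)$.

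Define the following functions of $g_\lambda$:
\begin{align*}
N_\lambda&=\E[M\mid g_\lambda],\\
Y_\lambda(z)&=\E\big[\Gamma_\lambda(z,v^*)\mid g_\lambda\big],\\
Y^+_\lambda(z)&=\E\big[\Gamma_\lambda(z,v^*)\1_{\{M>N_\lambda+w\}}\mid g_\lambda\big].
\end{align*}
The last two are the full and restricted influences of the outline. From \eqref{eq:hyp} and \eqref{eq:mass},
\begin{equation}\label{eq:Y}
0\le Y_\lambda^+(z)\le Y_\lambda(z),\qquad \E Y_\lambda(z)\le\frac1\lambda,\qquad \sum_z\rho_zY_\lambda(z)=\frac1\lambda .
\end{equation}
The gradient of $N_\lambda$ in $g_\lambda$ is the conditional law of $v^*$. Hence $dN_\lambda=\sum_z\sqrt{\rho_z}\,Y_\lambda(z)\,dB_\lambda(z)$, and
\begin{equation}\label{eq:S}
S:=\E(M-N_1)^2=\int_1^\infty\sum_z\rho_z\,\E\,Y_\lambda(z)^2\,d\lambda<\infty .
\end{equation}
The first lemma shows that one of the two factors in \eqref{eq:S} can be replaced by the restricted influence.

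\begin{lemma}\label{lem:ito}
$\displaystyle S\le36w^2+72\int_1^\infty\sum_z\rho_z\,\E\big[Y^+_\lambda(z)Y_\lambda(z)\big]\,d\lambda$.
\end{lemma}

\begin{proof}
Let $\Psi(x)=\frac12(x-w)_+^2$ and
\[
H_\lambda(g,a)=\E\,\Psi\Big(\max_v(g+\zeta_\lambda)_v-a\Big).
\]
This is a nondegenerate Gaussian convolution evaluated at $g-a\1$, so it is smooth. Its first derivatives in $(g,a)$ grow at most linearly. For fixed $a$, the process $H_\lambda(g_\lambda,a)$ is a martingale. Moreover,
\[
\partial_a^2H_\lambda\ge0,\qquad \partial_a\partial_{g_v}H_\lambda(g,a)=-\P(v^*=v,\ M>a+w\mid g_\lambda=g).
\]
The covariation of $g_\lambda(v)$ and $N_\lambda$ grows at rate $\sum_z\Gamma_\lambda(v,z)\rho_zY_\lambda(z)$. By It\^o's formula, the drift of $H_\lambda(g_\lambda,N_\lambda)$ is therefore at least $-\sum_z\rho_zY^+_\lambda(z)Y_\lambda(z)$. Its expectation is $\E\Psi(M-N_\lambda)$, which tends to $0$ as $\lambda\to\infty$. Thus
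\[
\E\Psi(M-N_1)\le\int_1^\infty\sum_z\rho_z\,\E\big[Y^+_\lambda(z)Y_\lambda(z)\big]\,d\lambda .
\]
Finally, \eqref{eq:skew} applied conditionally on $g_1$ gives
\[
S\le18\,\E(M-N_1)_+^2\le36w^2+72\,\E\Psi(M-N_1).\qedhere
\]
\end{proof}

\subsection{A Harnack inequality for influences}

Fix $\lambda$ and $z$. Write $N(g)$, $Y(g)$, $Y^+(g)$ for the values of $N_\lambda$, $Y_\lambda(z)$, $Y_\lambda^+(z)$ when $g_\lambda=g$.

\begin{lemma}\label{lem:harnack}
If $\|g-g'\|_\infty\le w/2$, then $Y(g')\ge\frac12Y^+(g)$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_\lambda$. For $\theta\in\R^V$, put
\[
F(\theta)=\P(\zeta\le\theta),\qquad p(\theta)=-\E[\zeta_z\mid\zeta\le\theta].
\]
Gaussian integration by parts gives $\sum_v\Gamma_\lambda(z,v)\partial_vF(\theta)=F(\theta)p(\theta)$. In particular $p\ge0$, and $p$ is decreasing by (G3). Since $\P(v^*=v,\ M\in dm\mid g_\lambda=g)=\partial_vF(m\1-g)\,dm$, we get
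\begin{equation}\label{eq:Yplus}
Y^+(g)=\int_{N(g)+w}^\infty F(m\1-g)\,p(m\1-g)\,dm\le\int_{N(g)+w}^\infty p(m\1-g)\,dm .
\end{equation}
In the same way, $Y(g')=\int_\R F(m\1-g')\,p(m\1-g')\,dm$.

Suppose that $m\ge N(g)+w/2$. Then $m\ge N(g')$. The median is at most the mean by \eqref{eq:skew}, so $F(m\1-g')\ge\frac12$. Also $m\1-g'\le(m+w/2)\1-g$. Hence
\[
Y(g')\ge\frac12\int_{N(g)+w/2}^\infty p\big((m+w/2)\1-g\big)\,dm ,
\]
which is half the right-hand side of \eqref{eq:Yplus}.
\end{proof}

\begin{lemma}\label{lem:iso}
There is a universal constant $C_0$ such that for all $z$ and all $\lambda\ge1$,
\[
\E\big[Y^+_\lambda(z)Y_\lambda(z)\big]\le C_0\lambda^{-1/2}\,\E Y_\lambda(z)+2e^{-6}\,\E\,Y_\lambda(z)^2 .
\]
\end{lemma}

\begin{proof}
Put $L=\log(e\lambda)$ and $x_0=C_0\lambda^{-1/2}$. Let $x\ge x_0$ be such that $\P(Y^+>x)>0$, and define $a$ by $\bar\Phi(a)=\P(Y^+>x)$. By \eqref{eq:Y} and Markov's inequality, $\bar\Phi(a)\le1/(C_0\sqrt\lambda)$. For a large enough universal $C_0$, this forces $a\ge\max(48,\sqrt L/2)$.

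Apply (G1) to $g_\lambda$ and the set $\{Y^+>x\}$, with $r=\kappa L$ and $\delta=48/\sqrt L$. We have $\delta\sqrt r=w/2$ and $a\delta-\delta^2/2\ge a\delta/2\ge12$. So Lemma \ref{lem:harnack} gives
\[
\P(Y>x/2)\ge e^{12}\,\P(Y^+>x)\qquad\text{for all }x\ge x_0 .
\]
Multiplying by $2x$ and integrating, we obtain $\E(Y^+-x_0)_+^2\le4e^{-12}\,\E Y^2$. Now use $Y^+\le x_0+(Y^+-x_0)_+$ and Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Insert Lemma \ref{lem:iso} into Lemma \ref{lem:ito}. By \eqref{eq:Y} and \eqref{eq:S},
\[
S\le36w^2+72\,C_0\int_1^\infty\lambda^{-3/2}\,d\lambda+144e^{-6}S .
\]
As $144e^{-6}<\frac12$, it follows that $S\lesssim\kappa$. The function $N_1$ is $1$-Lipschitz for the $\ell^\infty$ norm, so $\var N_1\le\max_v\var g_1(v)\le\kappa$ by the Poincar\'e inequality. Hence $\var M=S+\var N_1\lesssim\kappa$.
\end{proof}

\subsection{Exponential tails}

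\begin{proof}[Proof of Theorem \ref{thm:gff}]
By Lemma \ref{lem:lower}, only $\fl(M)^2\lesssim\Theta$ remains. Lemma \ref{lem:level} gives
\begin{equation}\label{eq:mumode}
\E\ip\mu\eta^2=\sum_{x,v}\mu_x\mu_vK(x,v)\le2\Theta .
\end{equation}
The field $\tilde\eta=\eta-\ip\mu\eta\1$ is the $\mu$-centered GFF, and its resistances satisfy
\[
\tilde R(A)\le2R(A)+4\Theta\le8\Theta\log(2/\mu(A)).
\]
Rescale the conductances and $b$ so that $8\Theta=1$. Let $\xi$ be an independent standard normal variable, and put $\varphi=\tilde\eta+\xi\1+b$. The maximizer of $\varphi$ has law $\mu$. With $\rho=\mu$ and $\lambda\ge1$,
\[
\mathrm{Cov}(\varphi)-\Gamma_\lambda=\Big(1-\frac1\lambda\Big)\1\1^T+\sum_{i\ge1}\frac{\lambda\,e_ie_i^T}{\gamma_i(\gamma_i+\lambda)}.
\]
This matrix is positive semidefinite, and its diagonal is $O(\log(e\lambda))$ by Lemma \ref{lem:coarse}. So Proposition \ref{prop:var} applies with a universal $\kappa$.

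It applies with the same $\kappa$ to $2^j$ independent copies of $\varphi$, placed on disjoint copies of the network, with $\rho=\mu$ on each. Indeed, the overall maximizer is also the maximizer of its own copy. Thus, writing $M'=\max_v\varphi_v$, the maximum $M'_j$ of $2^j$ independent copies of $M'$ has variance $O(1)$, uniformly in $j\ge0$.

Let $m_j$ be the median of $M'_j$. Then $\P(M_j'\le m_j)=\frac12$ and $\P(M_j'>m_{j+1})=1-2^{-1/2}$. The variance bound therefore gives $m_{j+1}-m_j\le C$, and
\[
\P(M'>m_0+Cj)\le\P(M'>m_j)=1-2^{-2^{-j}}\le2^{-j}.
\]
By \eqref{eq:skew} the lower tail obeys the same bound, so $\fl(M')\lesssim1$. Since $M=M'-\xi+\ip\mu\eta$, the triangle inequality and \eqref{eq:mumode} give $\fl(M)\lesssim1$.
\end{proof}

\section{The cover time}\label{sec:cover}

In this section the conductances are scaled so that $\C=1$, and $\eta$ is the $\pi$-centered GFF. Then $|E|M^2$ becomes $M^2/2$, and $\Theta=t_*$. Note that $M\ge0$.

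Put $\sigma^2=\thit$. By \eqref{eq:RA}, $K(x,x)=\E_\pi T_x$, so $|K(x,y)|\le\sigma^2$ for all $x,y$. Let
\[
W=\frac12\sum_x\pi_x\eta_x^2 .
\]
Jensen's inequality gives $\E e^{W/(2\sigma^2)}\le\sqrt2$, and hence
\begin{equation}\label{eq:W}
\P(W>y)\le\sqrt2\,e^{-y/(2\sigma^2)}.
\end{equation}

Let $X$ be the continuous-time walk with unit jump rate, started from $\pi$ and independent of $\eta$. Its generator is $\mathcal Lf(x)=-\Delta f(x)/\pi_x$. We write $\tau$ for its cover time, so that $\E\tau\le\tcov$.

\subsection{A transport identity}\label{sec:transport}

For $s\in\R$, let $T(s)$ be the first time by which $X$ has visited all of $\{v:\eta_v>s\}$, and let $x(s)=X_{T(s)}$. Thus $T(s)=0$ for $s\ge M$, while $\eta_{x(s)}>s$ for $s<M$.

List the vertices as $x_1,\dots,x_n$ in the order of their first visits, which occur at times $0=\tau_1<\dots<\tau_n=\tau$. Put $U_k=V\setminus\{x_1,\dots,x_k\}$ and $M_U=\max_{v\in U}\eta_v$, with $M_\emptyset=-\infty$. The events
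\[
\mathcal E_k(s)=\{M_{U_k}\le s<\eta_{x_k}\},\qquad 1\le k\le n,
\]
partition $\{s<M\}$. On $\mathcal E_k(s)$ we have $T(s)=\tau_k$ and $x(s)=x_k$.

\begin{prop}\label{prop:transport}
Let $\Lambda:\R\to\R$ be locally Lipschitz, and put $Z_s=T(s)+W+\Lambda(s\wedge M)$. If $\psi$ is smooth and bounded with bounded derivatives, then for all $a\in\R$,
\begin{equation}\label{eq:transport}
\E\psi\big(W+\Lambda(M)\big)-\E\psi(Z_a)=\int_a^\infty\E\Big[\big(\Lambda'(s)-\eta_{x(s)}\big)\psi'(Z_s);\ s<M\Big]\,ds,
\end{equation}
where the integral is understood as the limit of $\int_a^{a'}$ as $a'\to\infty$.
\end{prop}

\begin{proof}
Let $F(s,y)$ be smooth and bounded with bounded derivatives, and suppose that it vanishes for large $|s|$. We first show that
\begin{equation}\label{eq:weak}
\E\int_\R\big(\partial_sF-\eta_{x(s)}\partial_yF\big)\big(s,T(s)+W\big)\,ds=0 .
\end{equation}
For deterministic $t,x,U$, define
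\[
h(t,x,U)=\E\int_{M_U}^\infty(\partial_sF-\eta_x\partial_yF)(s,t+W)\,ds=-\E F(M_U,t+W)-\E[\eta_xJ],
\]
where $J=\int_{M_U}^\infty\partial_yF(s,t+W)\,ds$.

By \eqref{eq:K}, $\E[(\mathcal L\eta)_x\eta_v]=1-\1_{\{x=v\}}/\pi_x$. Gaussian integration by parts then gives $\E[(\mathcal L\eta)_xJ]=\E[D_xJ]$, where
\[
D_x=\sum_v\frac{\partial}{\partial\eta_v}-\frac1{\pi_x}\frac{\partial}{\partial\eta_x}.
\]
Since $\ip\pi\eta=0$, we have $D_xW=-\eta_x$. If $x\notin U\neq\emptyset$, then $D_xM_U=1$. For such $x$ and $U$,
\[
-\mathcal Lh(t,\cdot,U)(x)=\E[D_xJ]=-\E\,\partial_yF(M_U,t+W)-\E\Big[\eta_x\int_{M_U}^\infty\partial_y^2F(s,t+W)\,ds\Big]=\partial_th(t,x,U).
\]
So the bounded function $h(\cdot,\cdot,U)$ is space-time harmonic off $U$. By the strong Markov property and optional stopping,
\begin{equation}\label{eq:stop}
\E h(\tau_k,x_k,U_k)=\E h(\tau_{k+1},x_{k+1},U_k),\qquad1\le k<n .
\end{equation}

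Split the integral in \eqref{eq:weak} at the levels $M=M_{U_0}\ge M_{U_1}\ge\dots\ge M_{U_n}=-\infty$, and average over $\eta$ first. The left-hand side becomes
\[
\E h(0,x_1,U_0)+\sum_{k=1}^n\E\big[h(\tau_k,x_k,U_k)-h(\tau_k,x_k,U_{k-1})\big].
\]
By \eqref{eq:stop} this telescopes to $\E h(\tau_n,x_n,\emptyset)$. But $h(t,x,\emptyset)=0$, by the symmetry $\eta\mapsto-\eta$. This proves \eqref{eq:weak}.

Suppose now that $\Lambda$ is smooth. Take $F(s,y)=\chi(s)\psi(y+\Lambda(s))$, with $\chi$ an arbitrary smooth function of compact support, and write $\tilde Z_s=T(s)+W+\Lambda(s)$. Then \eqref{eq:weak} says that the continuous function $s\mapsto\E\psi(\tilde Z_s)$ has weak derivative
\[
\E\big[(\Lambda'(s)-\eta_{x(s)})\psi'(\tilde Z_s)\big].
\]
On $\{s\ge M\}$ we have $x(s)=X_0$ and $\tilde Z_s=W+\Lambda(s)$. Since $\E[\eta_{X_0}\mid\eta]=0$, this event contributes $\E[\Lambda'(s)\psi'(W+\Lambda(s));\,s\ge M]$. That is exactly the derivative of
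\[
\E\psi(\tilde Z_s)-\E\psi(Z_s)=\E\big[\psi(W+\Lambda(s))-\psi(W+\Lambda(M));\ s\ge M\big].
\]
Hence $\E\psi(Z_{a'})-\E\psi(Z_a)$ equals the integral in \eqref{eq:transport} taken over $[a,a']$. This extends to locally Lipschitz $\Lambda$ by mollification. Finally let $a'\to\infty$.
\end{proof}

Take $\Lambda(s)=s^2/2$, $a=0$ and $\psi$ increasing. The integrand in \eqref{eq:transport} is then nonpositive, and $Z_0\le\tau+W$. Therefore
\begin{equation}\label{eq:dom}
M^2/2+W\ \text{ is stochastically dominated by }\ \tau+W .
\end{equation}
This is a real-time counterpart of the domination in \cite{Lupu,Zhai}. It implies $\E M^2\le2\tcov$, and then $\E M^4\lesssim\tcov^2$ by Gaussian concentration.

\subsection{The overshoot}

To reverse \eqref{eq:dom} we must bound the overshoot $O(s)=(\eta_{x(s)}-s)\1_{\{s<M\}}$. Fix $b\ge2\sigma$ and $y\in\R$, and choose
\[
\Lambda(s)=\begin{cases}s^2/2+4\sigma^2\log(s/b),&s\ge b,\\ b^2/2-3b(b-s),&s\le b,\end{cases}
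\qquad\qquad
\psi(z)=\frac1{1+e^{-(z-y)/(6\sigma^2)}} .
\]
Then $0<\psi'\le\sigma^{-2}$ and $|(\log\psi')'|\le1/(6\sigma^2)$. Also $0\le\Lambda'(s)\le2s$ for $s>b$. Put $d(s)=\E[\psi'(Z_s);\,s<M]$.

\begin{lemma}\label{lem:over}
For $s\ge b$ and $u\ge0$,
\begin{align}
\P(O(s)>2u)&\le e^{-u(s+u)/\sigma^2},\label{eq:over1}\\
\E\big[\psi'(Z_s);\ O(s)>2u,\ W\le b^2/2\big]&\le e^{-u(s+u)/(2\sigma^2)}\,d(s+u).\label{eq:over2}
\end{align}
\end{lemma}

\begin{proof}
Condition on the walk, fix $k$, and write $x=x_k$. Let $h=uK(\cdot,x)/\sigma^2$, so that $\|h\|_\infty\le u$. Let
\[
B=\{\eta:M_{U_k}\le s,\ \eta_x>s+2u\}=\mathcal E_k(s)\cap\{O(s)>2u\}.
\]
If $\eta+h\in B$, then $\eta\in\mathcal E_k(s+u)$, and in particular $\eta_x>s+u$. The Gaussian density at $\eta+h$ is at most $e^{-u\eta_x/\sigma^2}$ times the density at $\eta$. So for every $f\ge0$,
\[
\E[f(\eta);\,B]\le e^{-u(s+u)/\sigma^2}\,\E\big[f(\eta+h);\,\mathcal E_k(s+u)\big].
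\]
Taking $f=1$ and summing over $k$ gives \eqref{eq:over1}.

Next take $f=\psi'(\tau_k+W+\Lambda(s))\1_{\{W\le b^2/2\}}$. If $W(\eta+h)\le b^2/2$, then
\[
|W(\eta+h)-W(\eta)|\le bu+u^2/2\le u(s+u).
\]
Moreover $|\Lambda(s+u)-\Lambda(s)|\le2u(s+u)$. Hence on $\mathcal E_k(s+u)$ we have $f(\eta+h)\le e^{u(s+u)/(2\sigma^2)}\psi'(Z_{s+u})$. Summing over $k$ gives \eqref{eq:over2}.
\end{proof}

\begin{lemma}\label{lem:levy}
For all $y\in\R$ and $D\ge56\sigma^2$,
\begin{equation}\label{eq:levy}
\begin{aligned}
\P(\tau>y+D)&\le\P(M^2/2>y)+Ce^{\ell-cD/\sigma^2},\\
\P(M^2/2>y+D)&\le\P(\tau>y)+Ce^{\ell-cD/\sigma^2}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{eq:dom} and \eqref{eq:W}. For the first, put $\varepsilon=e^{\ell-b^2/(8\sigma^2)}$. We bound the right-hand side of \eqref{eq:transport} from below, with $a=-b$.

For $s>b$ the integrand is $(4\sigma^2/s)\,d(s)-\E[O(s)\psi'(Z_s)]$. By \eqref{eq:over2} and the substitution $s'=s+u$,
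\[
\int_b^\infty\E\big[O(s)\psi'(Z_s);\,W\le b^2/2\big]\,ds
\le2\int_b^\infty d(s')\int_0^\infty e^{-us'/(2\sigma^2)}\,du\,ds'
=\int_b^\infty\frac{4\sigma^2}{s'}\,d(s')\,ds' .
\]
The event $\{W>b^2/2\}$ contributes at most $\sigma^{-2}\E[M^2;\,W>b^2/2]\lesssim\varepsilon$, by Cauchy--Schwarz and \eqref{eq:W}. So the integral over $[b,\infty)$ is at least $-C\varepsilon$.

Now let $s\le b$ and $s<M$. If $\eta_{x(s)}>b$, then $x(s)$ is also the last vertex of $\{\eta>b\}$ to be visited. So in all cases $\eta_{x(s)}\le b+O(b)$. Since $\Lambda'=3b$ here, \eqref{eq:over1} shows that the integral over $[-b,b]$ is at least
\[
-2b\,\sigma^{-2}\,\E(O(b)-2b)_+\ge-2e^{-2b^2/\sigma^2}.
\]
We conclude that
\begin{equation}\label{eq:reverse}
\E\psi(Z_{-b})\le\E\psi(W+\Lambda(M))+C\varepsilon .
\end{equation}

We have $Z_{-b}\ge T(-b)-6b^2$. Also $T(-b)=\tau$ unless $\eta_{x_n}\le-b$, which has probability at most $e^{-b^2/(2\sigma^2)}$ by independence. On the other side, \eqref{eq:W} and Markov's inequality show that $W\le b^2$ and $M\le\sigma e^{b^2/\sigma^2}$ outside an event of probability $O(\varepsilon)$. In that case $W+\Lambda(M)\le M^2/2+6b^2$. Finally,
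\[
\1_{\{z>y+b^2\}}-\varepsilon\le\psi(z)\le\1_{\{z>y-b^2\}}+\varepsilon .
\]
So \eqref{eq:reverse} gives $\P(\tau>y+7b^2)\le\P(M^2/2>y-7b^2)+C\varepsilon$. Since $y$ is arbitrary, the lemma follows with $D=14b^2$.
\end{proof}

\subsection{The coupling}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
We first check that \eqref{eq:levy} holds, with other constants, for the discrete-time walk from a fixed vertex $v$. By the Markov property, every hitting time of a vertex exceeds $y$ with probability $O(e^{-cy/\sigma^2})$.

A stationary walk covers $V$ no later than it hits $v$ and then covers $V$ afresh. A walk from $v$ covers $V$ no later than it hits an independent $\pi$-distributed vertex and then covers $V$ afresh. These two observations allow us to change the starting law.

The continuous cover time is a sum of $\tauc$ independent unit exponentials. The largest mean return time is at least $n$, so $\sigma^2\ge n-1$. For a suitable $C$, a union bound then gives $\P(\tauc>CD\sigma^2)\lesssim ne^{-2D}\le e^{-D}$. By Bernstein's inequality on the complementary event, the two cover times differ by more than $D$ with probability $O(e^{-cD/\sigma^2})$. Thus \eqref{eq:levy} holds with $\tauc$ in place of $\tau$.

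Now realize $\tauc$ and $M^2/2$ as increasing functions of one uniform variable. In this coupling \eqref{eq:levy} says that, for each $y$, the event that one of the two is at most $y$ and the other exceeds $y+D$ has probability $O(e^{\ell-cD/\sigma^2})$.

Let $m\ge1$ be an integer. If $|\tauc-M^2/2|>2D$, then either that event occurs for some $y\in\{0,D,\dots,mD\}$, or $\tauc>mD$. The latter has probability at most $e^\ell/m$. Choosing $m=\lceil e^{cD/(2\sigma^2)}\rceil$ gives
\[
\P\big(|\tauc-M^2/2|>2D\big)\lesssim e^{\ell-cD/(2\sigma^2)}.
\]
Since $\ell\ge\log2$, the theorem follows by taking $D$ to be a large multiple of $\sigma^2(\ell+r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $m=\E M$ and write
\[
\tfrac12M^2=\tfrac12m^2+m(M-m)+\tfrac12(M-m)^2 .
\]
Gaussian concentration gives $\|(M-m)^2\|_{\psi_1}\lesssim\sigma^2$. So, in the coupling of Theorem \ref{thm:coupling},
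\[
\big\|\tauc-\tfrac12m^2-m(M-m)\big\|_{\psi_1}\lesssim\ell\sigma^2 .
\]
This holds for every starting vertex. Taking expectations gives $|\tcov-m^2/2|\lesssim\ell\sigma^2$, and therefore $|m-\sqrt{2\tcov}|\lesssim\sigma\sqrt\ell$. Since $\fl(M)\lesssim\sigma$, we arrive at
\begin{equation}\label{eq:linear}
\big\|\tauc-\tcov-\sqrt{2\tcov}\,(M-\E M)\big\|_{\psi_1}\lesssim\ell\,\thit .
\end{equation}
By Theorem \ref{thm:gff}, $\fl(M)\asymp\sqrt{t_*}$, and the result follows.
\end{proof}

\subsection{Transitive graphs}

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
By symmetry $\mu=\pi$. For the same reason, $M$ has the law of $\eta_o$ conditioned on the convex event $\{\eta_o\ge\eta_v\text{ for all }v\}$, where $o$ is any fixed vertex. This law is log-concave. Log-concave laws on $\R$ have exponential tails on the scale of their standard deviation \cite{Bor}. So $\var M\asymp\fl(M)^2\asymp t_*$, and the statement about $\var\tauc$ follows from \eqref{eq:linear}.

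It remains to compare $t_*$ with
\[
\Sigma=\max_k\frac{t_1+\dots+t_k}{\log(k+1)},\qquad t_i=1/\gamma_i .
\]
By transitivity, \eqref{eq:r} does not depend on $v$. Averaging over $v$ shows that it equals
\[
r(\lambda)=\sum_{i\ge1}\frac{\lambda t_i^2}{1+\lambda t_i}=\sum_{i\ge1}\Big(t_i-\frac{t_i}{1+\lambda t_i}\Big).
\]
Hence $t_1+\dots+t_k\le r(\lambda)+k/\lambda$. Taking $\lambda=k/t_*$ and applying Lemma \ref{lem:coarse} gives $\Sigma\lesssim t_*$.

Conversely, fix $A$. Let $\alpha=\pi(\cdot\mid A)$, $L=1/\pi(A)$ and $q_i=\ip\alpha{e_i}$, so that $\sum_iq_i^2=L$. Then
\[
R(A)\le\sum_{i\ge1}t_iq_i^2\le\sum_{i\ge1}\frac{\lambda t_i^2}{1+\lambda t_i}\,q_i^2+\frac L\lambda\le r(\lambda)+\frac L\lambda .
\]
The last step holds because the sum is an average of the entries of a positive semidefinite matrix with diagonal $r(\lambda)$. Take $\lambda=L/\Sigma$. Since $t_i\le\Sigma\log(i+1)/i$,
\[
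r(\lambda)\le\sum_{i\le L^2}t_i+\lambda\sum_{i>L^2}t_i^2\lesssim\Sigma\log(2L).
\]
Thus $R(A)\lesssim\Sigma\log(2L)$, and $t_*\lesssim\Sigma$.
\end{proof}

\section{Open problems and further discussion}

Theorem \ref{thm:gff} is sharp on every network. Theorem \ref{thm:cover} gives the exact order only when $\sqrt{\tcov t_*}$ exceeds a constant multiple of $\ell\,\thit$. The loss comes from the overshoot in Section \ref{sec:cover}. On the complete graph the overshoot produces an essentially deterministic shift, which does not affect the fluctuations. In general, however, it may favor one part of the graph over another. A sharp formula should then involve the walk's own analogue of $\mu$.

\begin{question}
Define $t_*'$ as in \eqref{eq:tstar}, with $\mu$ replaced by the law of the last vertex visited by the stationary walk. Is $\fl(\tauc)+\thit\asymp\sqrt{\tcov\,t_*'}+\thit$ on every graph?
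\end{question}

A direct proof would need a substitute for the FKG inequality in Lemma \ref{lem:harnack}.

On graphs that are not transitive, $\fl(M)$ may be governed by a set that rarely contains the maximum, and the standard deviation can then be much smaller.

\begin{question}
Is there a formula for the order of $\var M$ on an arbitrary network, in terms of $\mu$ and the resistances of sets?
\end{question}

\end{document}
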